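\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ze}{\zeta}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\wed}{\wedge}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\title[Markov's inequality and extremal functions]{Markov's inequality and H\"older continuity of extremal functions}
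\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact subset of $\bC^n$ satisfies Markov's polynomial inequality if and only if its Siciak-Zaharjuta extremal function is H\"older continuous. This answers a question of Ple\'sniak. In particular, Markov sets are non-pluripolar and $L$-regular. We also find the optimal modulus of continuity. For Markov exponent $m$ it is $\de^{1/m}$ in the plane and $\de^{1/m}|\log\de|^{1-1/m}$ in every higher dimension. A sharp growth condition on Markov factors which guarantees $L$-regularity is obtained as well. Finally, Markov sets are characterized by a trace inequality for the complex Sobolev space, and their equilibrium measures satisfy the Moser-Trudinger inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\bC^n$ be a non-empty compact set. Denote by $\Lc$ the Lelong class of plurisubharmonic (psh) functions on $\bC^n$ with $u\leq\log^+|z|+O(1)$. The Siciak-Zaharjuta extremal function of $K$ is
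\[
U_K(z)=\sup\{u(z): u\in\Lc,\ u\leq0\text{ on }K\}.
\]
It is locally bounded exactly when $K$ is non-pluripolar. The set is called $L$-regular if $U_K$ is continuous, and it has the H\"older continuity property (HCP) if $U_K$ is H\"older continuous.

This function controls how elements of the complex Sobolev space $W^*$ of Dinh and Sibony \cite{DS06} restrict to $K$. Nguyen \cite{Ng26}, building on Vigny \cite{Vi07}, showed that the local functional capacity $\tc(\cdot)$ of $W^*$ vanishes precisely on pluripolar sets, and he bounded $\tc(K)$ in terms of the size of $U_K$ (see also \cite{NT26}). By a theorem of Dinh, Marinescu and Vu \cite{DMV}, functions in $W^*$ satisfy a Moser-Trudinger inequality with respect to the equilibrium measure $\mu_K=(dd^cU_K)^n$ whenever $K$ has HCP. Versions of HCP are also the hypothesis in the quantitative equidistribution of Fekete points \cite{DMN17}, and they have been studied on compact manifolds in \cite{Ng24}, \cite{Ahn26}. One would therefore like to know which sets have this property.

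There is a classical candidate for the answer. We call $K$ a \emph{Markov set} if there are constants $M>0$ and $m\geq1$ such that
\begin{equation}\label{eq:markov}
\|\nabla P\|_K\leq Mk^m\|P\|_K
\end{equation}
for all $k\geq1$ and all polynomials $P$ of degree at most $k$. Here $\|\cdot\|_K$ is the supremum norm on $K$. For real sets this inequality is closely tied to extension of smooth functions and to Sobolev type inequalities \cite{Pl90}, \cite{BM95}. It has been known since Siciak's work \cite{Si67} that HCP implies \eqref{eq:markov}. This is how Paw\l ucki and Ple\'sniak \cite{PP86} proved Markov's inequality for sets with polynomial cusps. Ple\'sniak asked whether the converse holds, and whether Markov sets are at least $L$-regular or non-pluripolar (see \cite{Pl90}, \cite{Pl06}, \cite{BB14}).

Our first main result answers all three questions. It also expresses the two properties in terms of $W^*$.

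\begin{thm}\label{thm:main}
Let $K$ be a compact subset of an open ball $\Om\subset\bC^n$. The following are equivalent.
\begin{itemize}
\item[(a)] $K$ is a Markov set.
\item[(b)] $U_K$ is H\"older continuous on $\bC^n$.
\item[(c)] There are a probability measure $\mu$ on $K$ and constants $A,\al,q>0$ such that
\begin{equation}\label{eq:trace}
\int|f|\,d\mu\leq A\|f\|_{L^1(\Om)}^\al
\end{equation}
for all $f\in W^*(\Om)$ which are continuous near $K$ and satisfy $\|f\|_*\leq1$, and
\begin{equation}\label{eq:nik}
\|P\|_K\leq Ak^q\int|P|\,d\mu
\end{equation}
for all $k\geq1$ and all polynomials $P$ of degree at most $k$.
\end{itemize}
If they hold, one can take $\mu=\mu_K$ in {\rm(c)}.
\end{thm}

The main implication is (a) $\Rightarrow$ (b). For $m=1$ it follows from Taylor's formula, and Totik \cite{To95} proved it for a class of Cantor sets on the line. Bia\l as-Cie\.z \cite{Bi98} showed that Markov sets in $\bC$ are not polar. With Eggink \cite{BE08} she showed that Markov sets in $\bR$ are regular. To our knowledge, regularity was not known for general Markov sets in $\bC$, and non-pluripolarity was not known for $n\geq2$.

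The closest general result is due to Baran and Bia\l as-Cie\.z \cite{BB14}. They proved that $U_K$ is H\"older continuous with exponent $1/m$ if and only if the derivatives of all orders satisfy an inequality of V.~Markov's type,
\begin{equation}\label{eq:vmarkov}
\|\partial^\beta P\|_K\leq A^{|\beta|}\frac{k^{m|\beta|}}{(|\beta|!)^{m-1}}\|P\|_K.
\end{equation}
Iteration of \eqref{eq:markov} gives this bound without the factorial, which is not enough to control $U_K$.

Theorem~\ref{thm:main} and its quantitative form below make the results of \cite{DMV} and \cite{Ng26} available on every Markov set.

\begin{cor}\label{cor:intro}
Assume that $K\subset B(0,1)$ satisfies \eqref{eq:markov}, and let $\Om=B(0,2)$.
\begin{itemize}
\item[(a)] $K$ is non-pluripolar and $L$-regular. Its Hausdorff dimension is at least $n/m$, and $\tc(K,\Om)\geq A^{-1}[\log(2+M)]^{-n}$ with $A=A(n,m)$.
\item[(b)] There are $\al,A>0$ such that $\int e^{\al|f|^2}d\mu_K\leq A$ for every quasi-continuous $f\in W^*(\Om)$ with $\|f\|_*\leq1$.
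\item[(c)] Suppose that $K\subset\bR^n$ and $0<\al<1/m$. There is $A>0$ such that for $a\in K$ and $0<\rho\leq1/2$ the set $E=K\cap\bar B(a,\rho)$ satisfies
\[
U_E(z)\leq A\rho^{-2}|z-a|^\al\quad\text{on }B(a,1),\qquad \tc(E,\Om)\geq A^{-1}|\log\rho|^{-n}.
\]
\end{itemize}
\end{cor}

The second main result determines exactly how much regularity \eqref{eq:markov} gives. Put
\[
K_\de=\{z:\dist(z,K)\leq\de\},\qquad \varpi_K(\de)=\sup_{K_\de}U_K.
\]
By Lemma~\ref{lem:elem}, $\varpi_K$ is a modulus of continuity for $U_K$ on all of $\bC^n$.

\begin{thm}\label{thm:sharp}
Let $m\geq1$.
\begin{itemize}
\item[(a)] If $K\subset\bC^n$ has diameter $D$ and satisfies \eqref{eq:markov}, then for all $\de>0$,
\[
\varpi_K(\de)\leq A(n,m)\,(M\de)^{\frac1m}\Big[\log\Big(2+\frac D\de\Big)\Big]^{1-\frac1m}.
\]
\item[(b)] If $K\subset\bC$ satisfies \eqref{eq:markov}, then $\varpi_K(\de)\leq Am(M\de)^{1/m}$ for all $\de>0$, where $A$ is an absolute constant.
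\item[(c)] Let $n\geq2$ and $m>1$. Let $\eta$ be a positive function with $\eta(\de)\to0$ as $\de\to0$. There is a compact set $K\subset\bC^n$ satisfying \eqref{eq:markov} for some $M$, such that
\[
\limsup_{\de\to0}\frac{\varpi_K(\de)}{\eta(\de)\,\de^{1/m}|\log\de|^{1-1/m}}=+\infty.
\]
\end{itemize}
\end{thm}

Thus, in every dimension, the infimum of the Markov exponents of $K$ is the reciprocal of the supremum of the H\"older exponents of $U_K$. In the plane, \eqref{eq:markov} and \eqref{eq:vmarkov} are equivalent with the same $m$. In higher dimensions this fails for every $m>1$.

Parts (a) and (b) are proved in Section~\ref{sec:modulus}, and part (c) in Section~\ref{sec:optimal}. We pass from psh functions to polynomials by the Ohsawa-Takegoshi theorem at a point and the mean value inequality, as in Demailly's approximation theorem \cite{De92}. This controls a polynomial on $K$ only if the weight is controlled on a neighborhood of $K$, which is what we are trying to prove. To avoid the circularity we estimate only the increment
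\[
\sup_{K_{2r}}u-\sup_{K_r}u,\qquad u\in\Lc,
\]
and then sum over dyadic $r$. In the plane the logarithm is removed by first subtracting from the weight the potential of a part of its Riesz measure.

The third main result treats arbitrary growth of the Markov factors
\[
M_k=M_k(K)=\sup\{\|\nabla P\|_K:\deg P\leq k,\ \|P\|_K\leq1\}.
\]

\begin{thm}\label{thm:series}
If $\sum_{k\geq1}k^{-2}\log^+M_k(K)<\infty$, then $K$ is $L$-regular. On the other hand, if $\phi\geq0$ is non-decreasing and $\sum_{k\geq1}k^{-2}\phi(k)=\infty$, then there is a pluripolar compact set in $\bC^n$ with $M_k=O(k^7e^{\phi(k)})$.
\end{thm}

It consists of Proposition~\ref{prop:series} and Example~\ref{ex:polar}. The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:intro} are completed in Section~\ref{sec:measures}.

\section{Definitions and elementary properties}

We write $dd^c=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$ and $\om=dd^c|z|^2$, and $dV$ is the Lebesgue measure. The closed disc of radius $\rho$ about $0\in\bC$ is $\cD_\rho$, and $\cD=\cD_1$. The letter $A$ stands for positive constants which may change from line to line. Standard facts of pluripotential theory can be found in \cite{BT82} and \cite{Kl91}. With this normalization, $\mu_K$ is a probability measure on $K$ when $K$ is $L$-regular.

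\subsection{The extremal function}
For $u\in\Lc$ and $r>0$ we set
\[
S_u(r)=\max_{K_r}u\in\bR.
\]
Part (c) of the next lemma is an observation of B\l ocki, see \cite{Si97}.

\begin{lem}\label{lem:elem}\mbox{}
\begin{itemize}
\item[(a)] For $u\in\Lc$ and $a\in K$ we have $u(z)\leq S_u(r)+\log^+(|z-a|/r)$. Hence $S_u(R)-S_u(r)\leq\log(R/r)$ for $R\geq r$.
\item[(b)] Let $r_j\searrow0$. If $S_u(r_j)-S_u(r_{j+1})\leq h_j$ for all $j\geq0$ and all $u\in\Lc$, then $\varpi_K(r_0)\leq\sum_{j\geq0}h_j$.
\item[(c)] We have $U_K(z+\ze)\leq U_K(z)+\varpi_K(|\ze|)$. In particular, if $\varpi_K(\de)\to0$ as $\de\to0$, then $U_K$ is finite and uniformly continuous.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) holds because the extremal function of $\bar B(a,r)$ is $\log^+(|z-a|/r)$. Now let $u\in\Lc$ satisfy $u\leq0$ on $K$. By upper semicontinuity, $\lim_jS_u(r_j)\leq0$. So $S_u(r_0)\leq\sum h_j$, which gives (b). The function $u(\cdot+\ze)-\varpi_K(|\ze|)$ is non-positive on $K$, hence it is at most $U_K$. This gives the inequality in (c). The finiteness follows from (a).
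\end{proof}

\subsection{Markov factors}
We use the Euclidean norm $|\nabla P|=\max_{|\ze|=1}|\partial_\ze P|$, where $\partial_\ze=\sum\ze_j\partial/\partial z_j$. The sequence $M_k$ is non-decreasing. The following facts are classical (see \cite{Pl90}).

\begin{lem}\label{lem:taylor}\mbox{}
\begin{itemize}
\item[(a)] Assume $M_k<\infty$ and $\deg P\leq k$. For $a\in K$ and $z\in\bC^n$,
\[
|P(z)-P(a)|\leq\big(e^{M_k|z-a|}-1\big)\|P\|_K.
\]
In particular, $\|P\|_{K_R}\leq e^{RM_k}\|P\|_K$.
\item[(b)] For every $\de>0$ we have $M_k\leq\de^{-1}e^{k\varpi_K(\de)}$. In particular, $\varpi_K(\de)=O(\de^{1/m})$ implies \eqref{eq:markov} for some $M$.
\end{itemize}
\end{lem}

\begin{proof}
For a unit vector $\ze$ we have $\|\partial_\ze^jP\|_K\leq M_k^j\|P\|_K$, so (a) follows from Taylor's formula. If $\|P\|_K\leq1$ and $\deg P\leq k$, then $|P|\leq e^{kU_K}$. Cauchy's estimate on discs of radius $\de$ gives the inequality in (b). For the last statement take $\de=k^{-m}$.
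\end{proof}

\subsection{The complex Sobolev space}
The material of this subsection is needed only from Section~\ref{sec:measures} on. Let $\Om$ be a ball. A real function $f\in W^{1,2}(\Om)$ lies in $W^*(\Om)$ if $df\wed d^cf\leq T$ for some closed positive $(1,1)$-current $T$ of finite mass. Its norm is given by
\[
\|f\|_*^2=\|f\|_{L^2(\Om)}^2+\inf_T\int_\Om T\wed\om^{n-1}.
\]
The capacity $\tc(E,\Om)$ is the infimum of $\|f\|_*^2$ over all $f\leq0$ with $f\leq-1$ a.e.\ near $E$. After truncation one may require $f=-1$ near $E$.

We use two results of \cite[Theorem~1.1 and Lemma~8.10]{Ng26}. First, a compact set $E\subset\Om$ is pluripolar if and only if $\tc(E,\Om)=0$. Second, for compact $E\subset B(0,1)$,
\begin{equation}\label{eq:AT}
\tc(E,B(0,2))\geq\frac1{A(n)}\Big(\sup_{B(0,2)}U_E\Big)^{-n}.
\end{equation}

\section{A basic inequality}

We need the following case of the extension theorem of Ohsawa and Takegoshi.

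\begin{thm}[\cite{OT87}]\label{thm:OT}
There is an absolute constant $A_0$ with the following property. Let $\psi$ be psh on $\bC^l$ and let $g$ be holomorphic on $H=\{z_l=0\}$, with $\int_H|g|^2e^{-\psi}dV<\infty$. Then $g$ has an entire extension $G$ with
\[
\int_{\bC^l}\frac{|G|^2e^{-\psi}}{(1+|z_l|^2)^2}\,dV\leq A_0\int_H|g|^2e^{-\psi}\,dV.
\]
For $l=1$ the last integral means $|g(0)|^2e^{-\psi(0)}$.
\end{thm}

\begin{lem}\label{lem:poly}
Let $t\geq0$ and let $\vphi$ be psh on $\bC^n$ with $\vphi\leq t\log^+|z|+O(1)$. Let $r>0$ and assume $\vphi(b)>-\infty$. There is a polynomial $P$ of degree less than $t+n$ such that $P(b)=e^{\vphi(b)}$ and
\begin{equation}\label{eq:L2}
\int_{\bC^n}|P|^2e^{-2\vphi}\Big(1+\frac{|z-b|^2}{r^2}\Big)^{-2n}dV\leq A_0^nr^{2n}.
\end{equation}
\end{lem}

\begin{proof}
After a translation and a dilation we have $b=0$ and $r=1$. Start from the constant $e^{\vphi(0)}$ at the origin. Apply Theorem~\ref{thm:OT} successively for $l=1,\dots,n$, with the psh weights
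\[
\psi_l=2\vphi(z_1,\dots,z_l,0,\dots,0)+2\sum_{j<l}\log(1+|z_j|^2).
\]
This gives an entire function $P$ with $P(0)=e^{\vphi(0)}$ and
\[
\int|P|^2e^{-2\vphi}\prod_{j=1}^n(1+|z_j|^2)^{-2}\,dV\leq A_0^n,
\]
which implies \eqref{eq:L2}. By the growth of $\vphi$, the function $|P|^2(1+|z|)^{-2t-4n}$ is integrable. The homogeneous components of $P$ are orthogonal on each sphere about $0$. So a non-zero component of degree $j$ must satisfy $2j-2t-4n<-2n$, that is, $j<t+n$.
\end{proof}

We can now compare the maxima of a function of $\Lc$ on two neighborhoods of $K$. No regularity of $K$ is assumed.

\begin{prop}\label{prop:key}
Let $K\subset\bC^n$ be a compact set of diameter $D$. For all $u\in\Lc$, $0<r\leq R$ and integers $k\geq1$,
\[
S_u(R)-S_u(r)\leq\frac{A(n)}k\Big[RM_k+\log\Big(2+\frac{D+R}r\Big)\Big].
\]
\end{prop}

\begin{proof}
We may assume $M_k<\infty$ and $S_u(r)=0$. If $k<n$, the inequality follows from Lemma~\ref{lem:elem}-(a). Let $k\geq n$ and put $t=k/n$. Then $t+n\leq k+1$, because $(k-n)(n-1)\geq0$.

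Choose $b\in K_R$ with $u(b)=S_u(R)$. Lemma~\ref{lem:poly} for $\vphi=tu$ gives a polynomial $P$ of degree at most $k$. Let $a\in K$. On $B(a,r)$ we have $\vphi\leq0$ and $|z-b|\leq D+R+r$. The mean value inequality and \eqref{eq:L2} yield
\[
|P(a)|^2\leq\frac A{r^{2n}}\int_{B(a,r)}|P|^2dV\leq A\Big(2+\frac{D+R}r\Big)^{4n}.
\]
This bounds $\|P\|_K$. By Lemma~\ref{lem:taylor}-(a),
\[
\frac kn\,S_u(R)=\log|P(b)|\leq RM_k+2n\log\Big(2+\frac{D+R}r\Big)+A.
\]
The logarithm is at least $\log2$, so it absorbs the last constant.
\end{proof}

\section{Modulus of continuity}\label{sec:modulus}

\subsection{Sets in $\bC^n$}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}-(a)]
Write $\ell(r)=\log(2+D/r)$. We claim that for all $u\in\Lc$ and $r>0$,
\begin{equation}\label{eq:step}
S_u(2r)-S_u(r)\leq A(Mr)^{\frac1m}\ell(r)^{1-\frac1m}.
\end{equation}
If $Mr>\ell(r)$ this is clear, since the left hand side is at most $\log2\leq\ell(r)$. Otherwise, let $k\geq1$ be the integer part of $x=(\ell(r)/(Mr))^{1/m}$. Then $k\geq x/2$ and $rM_k\leq Mrk^m\leq\ell(r)$. Also $\log(4+D/r)\leq2\ell(r)$. Proposition~\ref{prop:key} with $R=2r$ bounds the left hand side of \eqref{eq:step} by $A\ell(r)/x$, which is the claim.

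Now apply Lemma~\ref{lem:elem}-(b) with $r_j=2^{-j}\de$. Since $\ell(2^{-j}\de)\leq(1+j)\ell(\de)$,
\[
\varpi_K(\de)\leq A(M\de)^{\frac1m}\ell(\de)^{1-\frac1m}\sum_{j\geq1}(1+j)2^{-j/m}.
\]
The series converges, and the proof is complete.
\end{proof}

A different choice of scales gives the first half of Theorem~\ref{thm:series}.

\begin{prop}\label{prop:series}
If $\sum k^{-2}\log^+M_k<\infty$, then $U_K$ is continuous.
\end{prop}

\begin{proof}
As $M_k$ is non-decreasing, the assumption implies $\sum_j2^{-j}\log^+M_{2^j}<\infty$. Put $r_j=(2^j+M_{2^j})^{-1}$. Proposition~\ref{prop:key} with $k=2^j$ gives
\[
S_u(r_j)-S_u(r_{j+1})\leq h_j:=A\,2^{-j}\Big[1+\log\Big(2+\frac{D+1}{r_{j+1}}\Big)\Big],
\]
and $\sum h_j<\infty$. By Lemma~\ref{lem:elem}-(b), $\varpi_K(r_i)\leq\sum_{j\geq i}h_j\to0$. We conclude by Lemma~\ref{lem:elem}-(c).
\end{proof}

The second half comes from a variant of the lemniscate Cantor sets of Goncharov \cite{Go14}.

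\begin{expl}\label{ex:polar}
Let $\phi$ be as in Theorem~\ref{thm:series}. For $j\geq1$ put
\[
\veps_j=\tfrac14e^{\phi(2^{j-1})-\phi(2^j)},\qquad g_j(z)=(z^2-1)/\veps_j.
\]
If $|g_j(z)|\leq2$, then $1/2\leq|z|\leq2$. For $j\geq0$ let $K^j$ be the intersection of the decreasing compact sets $\{|g_s\circ\dots\circ g_{j+1}|\leq2\}$, $s>j$. Then $K^j=g_{j+1}^{-1}(K^{j+1})$, and this set is symmetric about $0$.

Let $\deg p\leq2k+1$ and $\|p\|_{K^j}\leq1$. Separating even and odd parts, we write $p=p_0\circ g_{j+1}+z\,p_1\circ g_{j+1}$. Here $\deg p_i\leq k$, and $|p_0|\leq1$, $|p_1|\leq2$ on $K^{j+1}$. Differentiation gives
\[
1+M_{2k+1}(K^j)\leq20\,\veps_{j+1}^{-1}\big(1+M_k(K^{j+1})\big),\qquad M_1(K^j)\leq2.
\]
Hence, for $2^s\leq k<2^{s+1}$,
\[
M_k(K^0)\leq\frac{3\cdot20^s}{\veps_1\cdots\veps_s}\leq3\cdot80^se^{\phi(2^s)}\leq3k^7e^{\phi(k)}.
\]

The leading coefficient $L_s$ of $g_s\circ\dots\circ g_1$ satisfies
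\[
2^{-s}\log L_s=\sum_{j=1}^s2^{-j}\log\frac1{\veps_j}\geq\frac12\sum_{j=1}^s2^{-j}\phi(2^j)-\frac{\phi(1)}2\longrightarrow\infty.
\]
The logarithmic capacity of $K^0$ is at most $(2/L_s)^{2^{-s}}$ for every $s$, so $K^0$ is polar. In $\bC^n$ the set $K^0\times\cD^{\,n-1}$ has the required properties.
\end{expl}

\subsection{Sets in the plane}
The logarithm in Proposition~\ref{prop:key} comes from the decay of the last factor in \eqref{eq:L2} away from $b$. In one variable this decay can be cancelled.

\begin{prop}\label{prop:plane}
There is an absolute constant $A$ such that for every compact set $K\subset\bC$ and all $u\in\Lc$, $r>0$ and $k\geq1$,
\[
S_u(4r)-S_u(2r)\leq\frac{A+4rM_k}k.
\]
\end{prop}

\begin{proof}
Assume $M_k<\infty$. Replacing $u$ by $\max\{u-S_u(2r),0\}$, we may suppose that $u\geq0$ and that $u=0$ on $K_{2r}$. Choose $b\in K_{4r}$ with $u(b)=S_u(4r)=:h$, and $a\in K$ with $|a-b|\leq4r$. We may also suppose that $kh\geq10$.

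The Riesz measure $\sigma=dd^cu$ vanishes on $\{\dist(\cdot,K)<2r\}$. Put $\Delta=\{|z-a|\leq8r\}$. By Jensen's formula, the mean of $u$ over $\partial\Delta$ is at most $\sigma(\Delta)\log4$. Since $u\geq0$, the bound for the Poisson kernel gives
\[
h\leq3\,\sigma(\Delta)\log4\leq5\,\sigma(\Delta).
\]
Thus $k\sigma(\Delta)\geq2$, and there is a positive measure $\nu\leq k\sigma$ of mass $2$ carried by $\Delta$. Set
\[
p(z)=\int\log\frac{|z-\ze|}r\,d\nu(\ze).
\]
As $k\sigma-\nu\geq0$, there is a subharmonic function $\vphi$ on $\bC$ with $ku=\vphi+p$ a.e. Both sides are subharmonic, so the equality holds everywhere. Clearly $\vphi\leq k\log^+|z|+O(1)$. Since $|b-\ze|\leq12r$ for $\ze\in\Delta$,
\begin{equation}\label{eq:phib}
\vphi(b)\geq kh-2\log12.
\end{equation}

Let $z\in K_r$ and $\ze\in\supp\nu$. Then $|z-\ze|\geq r$, and so $|z-b|\leq13|z-\ze|$. Hence $r^2+|z-b|^2\leq170|z-\ze|^2$. As $u(z)=0$ and $\nu$ has mass $2$, we obtain
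\[
e^{-2\vphi(z)}=e^{2p(z)}\geq170^{-2}\Big(1+\frac{|z-b|^2}{r^2}\Big)^2\qquad\text{on }K_r.
\]
Let $P$ be the polynomial given by Lemma~\ref{lem:poly} for $\vphi$, $b$ and $r$. Its degree is at most $k$. The last inequality and \eqref{eq:L2} give $\int_{K_r}|P|^2dV\leq170^2A_0r^2$. By the mean value inequality, $\|P\|_K$ is bounded by an absolute constant. Lemma~\ref{lem:taylor}-(a) now yields $\vphi(b)=\log|P(b)|\leq4rM_k+A$. Together with \eqref{eq:phib} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}-(b)]
For all $u\in\Lc$ and $r>0$ we have
\[
S_u(2r)-S_u(r)\leq A(Mr)^{1/m}.
\]
For $Mr>1$ this follows from Lemma~\ref{lem:elem}-(a). For $Mr\leq1$ apply Proposition~\ref{prop:plane} with $r/2$ in place of $r$, taking for $k$ the integer part of $(Mr)^{-1/m}$. Since $\sum_{j\geq1}2^{-j/m}\leq m/\log2$, Lemma~\ref{lem:elem}-(b) gives the result.
\end{proof}

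\begin{cor}\label{cor:VM}
There is an absolute constant $A$ with the following property. If $K\subset\bC$ satisfies \eqref{eq:markov}, then its logarithmic capacity is at least $1/(A^mM)$, and
\[
\|P^{(j)}\|_K\leq(A^mM)^j\frac{k^{mj}}{(j!)^{m-1}}\|P\|_K
\]
for all $j,k\geq1$ and all polynomials $P$ of degree at most $k$.
\end{cor}

\begin{proof}
Let $a\in K$. Theorem~\ref{thm:sharp}-(b) and Lemma~\ref{lem:elem}-(a) with $r=1/M$ give $U_K(z)\leq Am+\log^+(M|z-a|)$. This is the bound on the capacity. Next, Cauchy's estimate gives $\|P^{(j)}\|_K\leq j!\,\de^{-j}e^{k\varpi_K(\de)}\|P\|_K$. Take $M\de=(j/k)^m$ and use $j^j\geq j!$.
\end{proof}

\section{Optimality in higher dimensions}\label{sec:optimal}

In this section $m>1$ is fixed, and the constants $A$ depend only on $m$. We first construct sets in $\bC^2$ which satisfy \eqref{eq:markov} uniformly, each of which attains the bound of Theorem~\ref{thm:sharp}-(a) at one scale. Each set is a thin bidisc with several families of narrow spikes attached. A family of spikes controls polynomials of low degree as well as a full bidisc does. It controls psh functions less well, and the difference produces the logarithm.

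\subsection{The model sets}
Let $J$ be a large integer. Put
\[
N=2^{2^J},\qquad \veps=N^{1-m}\leq\tfrac12,\qquad N_i=2^iN\quad(i\geq0),
\]
\[
\rho_0=1,\qquad \rho_i=N^{-1}N_i^{1-m}\quad(i\geq1).
\]
For $0\leq i<J$ define
\[
q_i(z)=z^{N_i}+1-\veps,\qquad W_i=\{z\in\bC:|q_i(z)|\leq\veps\}.
\]
The set $W_i$ lies in $\cD$ and contains all roots of $z^{N_i}=-1$. Finally, let $W_J=\cD$ and
\[
E_J=\bigcup_{i=0}^JW_i\times\cD_{\rho_i}\subset\cD^{\,2}.
\]

\begin{lem}\label{lem:W}
Let $0\leq i\leq J$. Let $p$ be a polynomial in one variable of degree at most $k$, with $\|p\|_{W_i}\leq1$.
\begin{itemize}
\item[(a)] If $i<J$, then $|p|\leq\max\{1,|q_i|/\veps\}^{k/N_i}$ on $\bC$.
\item[(b)] We have $\|p'\|_{W_i}\leq ek/\veps$.
\item[(c)] If $N_i\geq8k$, then $\|p\|_{\cD}\leq2$.
\end{itemize}
\end{lem}

\begin{proof}
We use Bernstein's inequality $\|p'\|_{\cD}\leq k\|p\|_{\cD}$. It settles the case $i=J$, so let $i<J$. Part (a) is the maximum principle outside $W_i$.

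Let $z\in W_i$ and $|\ze|\leq s$. By Bernoulli's inequality,
\[
|q_i(z+\ze)|\leq\veps+(1+s)^{N_i}-1\leq\veps(1+s)^{N_i/\veps}.
\]
So (a) gives $|p(z+\ze)|\leq(1+s)^{k/\veps}$. Cauchy's estimate with $s=\veps/k$ proves (b).

Each point of the unit circle is within distance $\pi/N_i$ of a root of $z^{N_i}=-1$. Hence $\|p\|_{\cD}\leq1+(\pi k/N_i)\|p\|_{\cD}$, which gives (c).
\end{proof}

\begin{lem}\label{lem:model-markov}
We have $M_k(E_J)\leq Ak^m$ for all $k\geq1$.
\end{lem}

\begin{proof}
Let $P(z,w)$ have degree at most $k$, with $\|P\|_{E_J}\leq1$. If $k\leq N/8$, then Lemma~\ref{lem:W}-(c) for $i=0$ gives $|P|\leq2$ on $\cD^{\,2}$. Both partial derivatives are then at most $2k$ there.

Assume from now on that $k>N/8$. Lemma~\ref{lem:W}-(b) gives
\[
|\partial_zP|\leq ekN^{m-1}\leq Ak^m\quad\text{on }E_J.
\]
On $W_0\times\cD$ we have $|\partial_wP|\leq k$. It remains to estimate $\partial_wP$ at a point $(z,w)\in W_i\times\cD_{\rho_i}$ with $1\leq i\leq J$.

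Let $s$ be the least index with $N_s\geq8k$. Then $s\geq1$ and $N_s<16k$. Put $\rho=\rho_{\min\{i,s\}}$, so that
\begin{equation}\label{eq:rho}
|w|\leq\rho,\qquad N^{-1}(16k)^{1-m}\leq\rho\leq N^{-m}.
\end{equation}
We have $|P(z,\cdot)|\leq2$ on $\cD_\rho$. This is clear if $i\leq s$, and it follows from Lemma~\ref{lem:W}-(c) for $W_s$ if $s<i$. Moreover, Lemma~\ref{lem:W}-(a) for $W_0$ shows that on $\cD^{\,2}$,
\[
|P|\leq(2/\veps)^{k/N}\leq N^{mk/N}\leq\rho^{-k/N}.
\]
By the maximum principle on an annulus,
\[
|P(z,\ze)|\leq2(|\ze|/\rho)^{k/N}\quad\text{for }\rho\leq|\ze|\leq1.
\]
The disc with center $w$ and radius $\rho N/(8k)$ lies in $\cD_{2\rho}\subset\cD$. On this disc $|P(z,\cdot)|\leq2e^{1/8}\leq3$. Cauchy's estimate and \eqref{eq:rho} give
\[
|\partial_wP(z,w)|\leq\frac{24k}{N\rho}\leq24\cdot16^{m-1}k^m.\qedhere
\]
\end{proof}

Write $\de_J=\rho_J$ and $\Theta(\de)=\de^{1/m}|\log\de|^{1-1/m}$. Note that $(1,\de_J)\in E_J$, and that $\de_J\to0$ as $J\to\infty$.

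\begin{lem}\label{lem:model-psh}
There is a psh function $u_J$ on $\bC^2$, with $e^{u_J}$ continuous, such that
\[
u_J\leq0\ \text{ on }E_J,\qquad u_J\leq A(1+\log^+|(z,w)|),\qquad u_J(1,2\de_J)\geq\Theta(\de_J)/A.
\]
\end{lem}

\begin{proof}
Define
\[
u_J(z,w)=\frac1N\log\frac{|w|}{\rho_J}+\sum_{i=0}^{J-1}\frac{a_i}{N_i}\log\frac{|q_i(z)|}{2-\veps},
\qquad a_i=2^i\,\frac{\log(\rho_i/\rho_J)}{\log(1/\veps)}.
\]
The $i$-th term of the sum is at most $a_i\log^+|z|$. Hence $u_J\leq0$ on $W_J\times\cD_{\rho_J}$. On $W_i\times\cD_{\rho_i}$ with $i<J$ we get
\[
u_J\leq\frac1N\log\frac{\rho_i}{\rho_J}+\frac{a_i}{N_i}\log\veps=0.
\]

Next, $\rho_J=N^{-m}2^{-J(m-1)}$. Therefore
\[
\log(1/\rho_J)\leq2m\,2^J,\qquad \log(1/\veps)=(m-1)2^J\log2.
\]
It follows that $a_0\leq A$ and $N^{-1}\log(1/\rho_J)\leq A$. For $1\leq i<J$ we have $a_i=(J-i)2^{i-J}$, and these numbers have sum at most $2$. This proves the growth bound.

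Finally, $q_i(1)=2-\veps$, so $u_J(1,2\de_J)=N^{-1}\log2$. On the other hand,
\[
\Theta(\de_J)\leq N^{-1}2^{-J(1-\frac1m)}(2m\,2^J)^{1-\frac1m}\leq2m/N.\qedhere
\]
\end{proof}

\subsection{A single compact set}
We now place infinitely many model sets so that the distinguished point of each one stays away from all the others.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}-(c)]
It is enough to treat $n=2$, since for larger $n$ one can take the product with $\cD^{\,n-2}$. For $\nu\geq1$ let
\[
c_\nu=e^{\sqrt{-1}/\nu},\qquad \tau_\nu(z,w)=\Big(c_\nu\frac{1+z}2,\,w\Big),\qquad \psi_\nu(z)=\log\frac{|1+\bar c_\nu z|}2.
\]
Then $\tau_\nu(\cD^{\,2})=\Delta_\nu\times\cD$, where $\Delta_\nu\subset\cD$ is the closed disc with diameter $[0,c_\nu]$. The function $\psi_\nu$ vanishes at $c_\nu$ and is negative elsewhere on $\cD$. The closure of $\bigcup_{\nu'\neq\nu}\Delta_{\nu'}$ does not contain $c_\nu$. So $\psi_\nu\leq-\theta_\nu$ on this closure, for some $0<\theta_\nu\leq1$.

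Choose $J_\nu\to\infty$ such that $\eta(\de_{J_\nu})\leq\theta_\nu/\nu$. Let $K$ be the closure of $\bigcup_\nu\tau_\nu(E_{J_\nu})$. By Lemma~\ref{lem:model-markov}, the sets $\tau_\nu(E_{J_\nu})$ satisfy \eqref{eq:markov} with a common constant. Hence so does $K$.

By Lemma~\ref{lem:model-psh} there is $A_1=A_1(m)$ with $u_{J_\nu}\circ\tau_\nu^{-1}\leq A_1$ on $\cD^{\,2}$. The function
\[
v_\nu=u_{J_\nu}\circ\tau_\nu^{-1}+A_1\theta_\nu^{-1}\psi_\nu
\]
is therefore non-positive on every set $\tau_{\nu'}(E_{J_{\nu'}})$, including the one with $\nu'=\nu$. Since $e^{v_\nu}$ is continuous, $v_\nu\leq0$ on $K$. Also $\theta_\nu v_\nu/A\in\Lc$ for a suitable $A=A(m)$. As $(c_\nu,\de_{J_\nu})\in K$, we conclude that
\[
\varpi_K(\de_{J_\nu})\geq U_K(c_\nu,2\de_{J_\nu})\geq\frac{\theta_\nu}A\,\Theta(\de_{J_\nu})\geq\frac\nu A\,\eta(\de_{J_\nu})\,\Theta(\de_{J_\nu}).\qedhere
\]
\end{proof}

\section{Equilibrium measures and capacity}\label{sec:measures}

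\subsection{Characterization by measures}
For an $L$-regular set, $\mu_K$ satisfies \eqref{eq:nik} with a subexponential factor in place of $k^q$, by Nguyen Thanh Van and Zeriahi \cite{NZ83}. H\"older continuity makes the factor polynomial.

\begin{lem}\label{lem:nik}
If $U_K$ is H\"older continuous, then $\mu_K$ satisfies \eqref{eq:nik} for some $A,q>0$.
\end{lem}

\begin{proof}
Let $\deg P\leq k$ and $\|P\|_K=|P(a)|=1$ with $a\in K$. By the assumption and Lemma~\ref{lem:taylor}, there are $A,s>0$ depending only on $K$ such that
\[
|P|\geq1/e\quad\text{and}\quad U_K\leq1/k\qquad\text{on }B:=B(a,k^{-s}/A).
\]
Let $\psi=\frac12\log(1+|z|^2)$ and $b=4+\frac12\max_K\psi$. Consider the continuous psh function
\[
v=\frac1{2k}\max\{\log|P|,-b\}+\frac\psi{4k}+\frac2k.
\]
Since $v\leq\frac34\log^+|z|+O(1)$ and $U_K\geq\log^+|z|-O(1)$, the open set $G=\{U_K<v\}$ is bounded. It contains $B$. On $G\cap K$ we have $v>0$, which forces $|P|>e^{-b}$. The comparison principle \cite{BT82} gives
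\[
e^b\int|P|\,d\mu_K\geq\mu_K(G)\geq\int_G(dd^cv)^n\geq(4k)^{-n}\int_B(dd^c\psi)^n\geq\frac{k^{-n-2ns}}A.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:converse}
Condition {\rm(c)} of Theorem~\ref{thm:main} implies that $K$ is a Markov set.
\end{lem}

\begin{proof}
Suppose $f\in W^*(\Om)$ equals $-1$ near $K$. Applying \eqref{eq:trace} to $f/\|f\|_*$ gives $\|f\|_*\geq1/A$. Thus $\tc(K,\Om)>0$. So $K$ is non-pluripolar and $U_K$ is locally bounded.

Let $\deg P\leq k$ and $\|P\|_K\leq1$. The continuous psh function $u=\frac1k\log^+|P|$ satisfies $0\leq u\leq U_K$ and $du\wed d^cu\leq dd^cu^2$. By the Chern-Levine-Nirenberg inequality, its $W^*$-norm on any fixed ball is bounded independently of $P$ and $k$. Hence, for $|\ze|\leq1$, the function $f=u(\cdot+\ze)-u$ satisfies $\|f\|_*\leq A$ and $\|f\|_{L^1(\Om)}\leq A|\ze|$.

Put $Q=P(\cdot+\ze)$. On $K$ we have $f=\frac1k\log^+|Q|$. So \eqref{eq:trace} gives $\mu(\{|Q|>e\})\leq Ak|\ze|^\al$. By \eqref{eq:nik},
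\[
\|Q\|_K\leq Ak^q+Ak^{q+1}|\ze|^\al\|Q\|_K.
\]
There is $A'$ such that the last term is at most $\frac12\|Q\|_K$ whenever $|\ze|\leq\de:=k^{-(q+1)/\al}/A'$. Therefore $\|P\|_{K_\de}\leq Ak^q$. Cauchy's estimate gives \eqref{eq:markov} with $m=q+(q+1)/\al$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (a). By Theorem~\ref{thm:sharp}-(a) and Lemma~\ref{lem:elem}, $U_K$ is H\"older continuous with every exponent less than $1/m$. Next, (b) implies (c) with $\mu=\mu_K$, by Lemma~\ref{lem:nik} and Lemma~\ref{lem:DKN} of the appendix. Finally, (c) implies (a) by Lemma~\ref{lem:converse}.
\end{proof}

\subsection{The size of Markov sets}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
(a) Since $U_K$ is continuous, $K$ is $L$-regular and non-pluripolar. For $a\in K$, the Chern-Levine-Nirenberg inequality and a dilation give
\[
\mu_K(B(a,r))\leq A\,\varpi_K(2r)^n.
\]
This is $O(r^{n\al})$ for every $\al<1/m$. The mass distribution principle gives the bound on the dimension.

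Next, take $\de=(2+M)^{-2}$. Theorem~\ref{thm:sharp}-(a) shows that $\varpi_K(\de)\leq A(n,m)$. By Lemma~\ref{lem:elem}-(a), $U_K\leq A\log(2+M)$ on $\Om$. Now apply \eqref{eq:AT}.

(b) By \cite[Theorem~1.2]{DMV}, this inequality holds on compact subsets of $\Om$ for the Monge-Amp\`ere measure of any H\"older continuous psh function. We apply it to $U_K$.

(c) Let $u\in\Lc$ with $u\leq0$ on $E$. We may assume that $u\geq0$ and that $H:=\max_{\bar B(a,\rho)}u>0$. (If $H=0$, the bounds below follow from $u\leq\log^+(|z-a|/\rho)$.) Write $y=\operatorname{Im}z$ and consider the psh function
\[
v=\frac{\rho u}H-\frac1\rho\operatorname{Re}\sum_{j=1}^n(z_j-a_j)^2=\frac{\rho u}H-\frac{|z-a|^2-2|y|^2}\rho.
\]
On $\partial B(a,\rho)$ we have $v\leq2|y|$. So the function $\tilde v$, equal to $\max\{v,2|y|\}$ in $B(a,\rho)$ and to $2|y|$ elsewhere, is psh on $\bC^n$. It vanishes on $K$, because $K\subset\bR^n$. It is at most $6$ on $\bar B(0,3)$.

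Since $15\log(3/2)>6$, the function $\max\{\tilde v/15,\log(|z|/2)\}$ on $B(0,3)$ extends by $\log(|z|/2)$ to an element of $\Lc$. Hence $\tilde v\leq15\,U_K$ on $B(0,3)$. As $U_K(z)\leq A|z-a|^\al$, we obtain on $B(a,\rho)$
\begin{equation}\label{eq:local}
\frac{u(z)}H\leq\frac{15\,U_K(z)}\rho+\frac{|z-a|^2}{\rho^2}\leq A_1\frac{|z-a|^\al}\rho,
\end{equation}
where $A_1\geq1$ depends only on $K$ and $\al$.

Put $s=(\rho/(2A_1))^{1/\al}<\rho$. By \eqref{eq:local}, $u\leq H/2$ on $\bar B(a,s)$. Lemma~\ref{lem:elem}-(a) for the set $\{a\}$ gives $H\leq H/2+\log(\rho/s)$. So $H\leq A|\log\rho|$. The same lemma then gives $u\leq A|\log\rho|$ on $\Om$. Taking the supremum over $u$ and using \eqref{eq:AT}, we get the bound on $\tc(E,\Om)$. The bound on $U_E$ follows from \eqref{eq:local} when $|z-a|<\rho$. When $\rho\leq|z-a|<1$ it follows from $u\leq A|\log\rho|\leq A\rho^{\al-2}$.
\end{proof}

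\section{Appendix}

The proof of Theorem~\ref{thm:main} used the following estimate of Dinh, Ko\l odziej and Nguyen \cite{DKN} (see also \cite[Remark~8.9]{Ng26}). We include a proof of the form needed here.

\begin{lem}\label{lem:DKN}
Let $U$ be a H\"older continuous psh function on $\bC^n$, and let $K$ be a compact subset of a ball $\Om$. Then the restriction of $(dd^cU)^n$ to $K$ satisfies \eqref{eq:trace} for some $A,\al>0$.
\end{lem}

\begin{proof}
Fix a ball $\Om'$ with $K\subset\Om'\subset\subset\Om$. We replace $f$ by $|f|$ and then by its standard regularizations. These converge uniformly on $K$, and their $W^*$- and $L^1$-norms on $\Om'$ do not exceed those of $f$ on $\Om$. So we may assume that $f\geq0$ is smooth on $\Om'$ with $\|f\|_*\leq1$. After dividing $f$ by a fixed constant, we may also assume $0<t:=\|f\|_{L^1(\Om')}\leq1$.

We prove by induction on $0\leq j\leq n$ that for every compact set $L\subset\Om'$,
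\[
\int_Lf\,(dd^cU)^j\wed\om^{n-j}\leq A\,t^{\al_j}
\]
with some $\al_j>0$. The case $j=0$ is clear. For $j\geq1$ put $S=(dd^cU)^{j-1}\wed\om^{n-j}$. Let $\chi\geq0$ be a cut-off function in $\Om'$ equal to $1$ on $L$. Let $U_\veps$ be the standard regularization of $U$ and put $g=U-U_\veps$. If $\beta$ is a H\"older exponent of $U$, then $|g|\leq A\veps^\beta$ and $dd^cU_\veps\leq A\veps^{-2}\om$ on $\Om$ for $0<\veps\leq1$.

By the induction hypothesis, integration by parts and the Cauchy-Schwarz inequality,
\[
\int\chi f\,dd^cU\wed S\leq A\veps^{-2}t^{\al_{j-1}}+I_1^{1/2}I_2^{1/2},
\]
where
\[
I_1=\int d(\chi f)\wed d^c(\chi f)\wed S,\qquad I_2=\int_{\supp\chi}dg\wed d^cg\wed S.
\]
On $\supp\chi$ the mass of $df\wed d^cf\wed S$ is bounded by the Chern-Levine-Nirenberg inequality. The mass of $f^2\om\wed S$ is bounded there too, since the unit ball of $W^*$ is locally bounded in $L^2$ of any mixed Monge-Amp\`ere measure of bounded psh functions \cite[Lemma~2.5]{DMV}. Hence $I_1\leq A$. Moreover, $I_2\leq A\sup_\Om|g|\leq A\veps^\beta$ by \cite[Lemma~2.1]{DMV}. The choice $\veps=t^{\al_{j-1}/4}$ completes the induction.
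\end{proof}

\end{document}
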